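\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{claim}[equation]{Claim}
\theoremstyle{remark}
\newtheorem{remark}[equation]{Remark}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}
\newtheorem{example}[equation]{Example}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\eps}{\varepsilon}
\newcommand{\ip}[1]{\langle #1\rangle}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\Rm}{Rm}
\DeclareMathOperator{\Ent}{Ent}

\begin{document}

\title{Differential Harnack Inequalities without Curvature}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

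\begin{abstract}
The Li-Yau differential Harnack inequality and the Bakry-\'Emery gradient estimate are traditionally derived from a lower bound on the Ricci curvature. We characterize the spaces on which they hold up to constants. On a complete noncompact Riemannian or sub-Riemannian manifold, the inequality
$$\alpha\frac{\Delta f_t}{f_t}-\frac{|\nabla f_t|^2}{f_t^2}+\frac{\beta}{t}\geq 0$$
holds for all positive heat flows $f_t=P_tf$, with some constants $\alpha,\beta$, if and only if the manifold satisfies volume doubling, the Poincar\'e inequality, and Yau's gradient estimate for harmonic functions. Given the first two conditions, it is also equivalent to the estimate $|\nabla P_tf|\leq CP_t|\nabla f|$.

The main tool is a convexity theorem on path space. In Euclidean space Haslhofer, Kopfer and Naber obtain convexity by translating the path. We change its clock instead, which is possible on any space and requires only doubling and the Poincar\'e inequality.

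As applications, on every Carnot group and for every symmetric H\"ormander sum of squares on a closed manifold, we prove the Li-Yau inequality for each $\alpha>1$, a Matrix Harnack inequality, and the estimate $|\nabla P_tf|\leq CP_t|\nabla f|$. There is no restriction on the step or on abnormal geodesics. We also show that doubling and the Poincar\'e inequality alone imply the log-Sobolev inequality for heat kernel measures.
\end{abstract}

\tableofcontents

\section{Introduction}

\subsubsection*{Differential Harnack Inequalities and Curvature}

We start from three classical estimates. Let $(M^n,g)$ be complete with $\Ric\geq0$, and let $f_t=P_tf$ be the heat flow of a function $f$. If $f$ is positive, then Li and Yau \cite{LY} proved that
\begin{equation}\label{e:LY0}
\frac{\Delta f_t}{f_t}-\frac{|\nabla f_t|^2}{f_t^2}+\frac{n}{2t}\geq0\, .
\end{equation}
Under the same curvature assumption one has the estimate of Bakry and \'Emery \cite{BE},
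\begin{equation}\label{e:BE0}
|\nabla P_tf|\leq P_t|\nabla f|\, .
\end{equation}
If moreover $\sec\geq0$ and $\nabla\Ric=0$, then \eqref{e:LY0} is the trace of Hamilton's inequality \cite{Ham},
\begin{equation}\label{e:Ham0}
\nabla^2\ln f_t+\frac{g}{2t}\geq0\, .
\end{equation}
Haslhofer, Kopfer and Naber \cite{HKN} lifted \eqref{e:LY0} and \eqref{e:Ham0} to path space. On a general manifold their inequalities carry error terms depending on $\Rm$ and $\nabla\Ric$.

On manifolds, all of these results come from commuting derivatives and controlling the resulting curvature term. So do the versions of \eqref{e:LY0} under integral curvature bounds \cite{ZZ,Car}, and those for certain sub-Riemannian structures of step two \cite{CY,BG}. For the integrated form of \eqref{e:LY0} it has long been known that curvature is not the issue: by the theorem of Grigor'yan \cite{Gri} and Saloff-Coste \cite{SC92}, the parabolic Harnack inequality is equivalent to volume doubling together with the Poincar\'e inequality. The aim of this paper is to prove the corresponding theorem for the differential Harnack inequality.

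\subsubsection*{The Setting and Path Space}

Throughout, $M$ is a connected manifold without boundary, $\mu$ is a smooth positive measure, and $X_1,\ldots,X_m$ are smooth vector fields whose iterated brackets span every tangent space. We write
\begin{equation}
\nabla f=(X_1f,\ldots,X_mf)\, ,\qquad \Delta=-\sum_{i=1}^mX_i^\ast X_i\, ,
\end{equation}
with adjoints taken in $L^2(\mu)$, and we assume that the associated Carnot-Carath\'eodory distance $d$ is complete. Every complete weighted Riemannian manifold is of this form. We denote by $p_t(x,y)$ the kernel of $P_t=e^{t\Delta}$, and by $V(x,r)$ the measure of the ball $B(x,r)$. A \emph{positive heat flow} is a function $f_t=P_tf$, where $f\geq0$ is a nonzero element of $L^p(\mu)$ for some $1\leq p\leq\infty$.

\begin{definition}[Harnack manifold]
We call $M$ a Harnack manifold if there is a constant $C_0$ such that for every ball $B=B(x,r)$ and every Lipschitz function $f$, with mean $f_B$ over $B$,
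\begin{equation}\label{e:VDPI}
V(x,2r)\leq C_0V(x,r)\qquad\text{and}\qquad \int_B|f-f_B|^2\,d\mu\leq C_0r^2\int_B|\nabla f|^2\,d\mu\, .
\end{equation}
\end{definition}

These conditions are invariant under bi-Lipschitz changes of the metric and bounded changes of the density, so they allow arbitrarily large curvature of either sign.

The heat kernel determines the Wiener measure on the space of continuous paths $\gamma$ starting at $x$. If $t_i=s_1+\cdots+s_i$ and $x_0=x$, then the cylinder function $f(\gamma_{t_1},\ldots,\gamma_{t_k})$ has expectation
\begin{equation}\label{e:cyl}
H_{s_1,\ldots,s_k}f(x)=\int_{M^k}f(x_1,\ldots,x_k)\prod_{i=1}^kp_{s_i}(x_{i-1},x_i)\,d\mu(x_1)\cdots d\mu(x_k)\, .
\end{equation}

\subsection{Convexity on Path Space}

The first theorem of \cite{HKN} says that for a positive function $F$ on the path space of $\R^n$, the functional $h\mapsto\ln\E[F(\gamma+h)]+\frac14\|h\|^2$ is convex on the Cameron-Martin space. The proof is an application of H\"older's inequality, and the result contains \eqref{e:Ham0}. That statement has no direct analogue on manifolds, because paths can no longer be translated. They can, however, be run at a different speed. For this variation, convexity holds in great generality.

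\begin{theorem}[Convexity]\label{t:convex}
Let $M$ be a Harnack manifold. There are constants $b,N>0$, depending only on $C_0$, such that for all $x\in M$, all $k\geq1$, and every nonzero $f\geq0$ in $L^\infty(M^k)$, the function
\begin{equation}
(\sigma_1,\ldots,\sigma_k)\mapsto\ln H_{s_1,\ldots,s_k}f(x)+N\sum_{i=1}^k\ln s_i\, ,\qquad s_i=\sigma_i^{-1/b}\, ,
\end{equation}
is convex on $(0,\infty)^k$ and nonincreasing in each variable.
\end{theorem}

\begin{example}
For $k=1$ the monotonicity reads $\frac{\Delta f_t}{f_t}+\frac Nt\geq0$. This is \eqref{e:LY0} with the gradient term removed. It therefore holds, for instance, for every metric which is bi-Lipschitz to one with $\Ric\geq 0$.
\end{example}

The theorem comes from a two-sided estimate for the heat kernel. Here and below we abbreviate
\begin{equation}
D=D(x,y,t)=1+\frac{d(x,y)^2}{t}\, .
\end{equation}

\begin{theorem}[Differential Harnack inequality in time]\label{t:time}
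Let $M$ be a Harnack manifold. There are constants $c,C,N>0$, depending only on $C_0$, such that for all $x,y\in M$ and $t>0$,
\begin{equation}\label{e:time}
cD-N\leq t\,\partial_t\ln p_t(x,y)\leq CD\qquad\text{and}\qquad t^2\partial_t^2\ln p_t(x,y)\geq-CD\, .
\end{equation}
\end{theorem}

To see what is at stake, recall that the standard upper and lower Gaussian bounds have different constants in the exponent. They determine $p_t$ only up to a factor $e^{CD}$. Dividing the standard bound for $\partial_tp_t$ by the lower bound for $p_t$ thus gives an estimate which is exponential in $D$, whereas \eqref{e:time} is linear in $D$, as in $\R^n$. The second inequality in \eqref{e:time} may be viewed as a quantitative form of the log-convexity in time of positive ancient solutions, see \cite{LZ}.

\subsection{Differential Harnack Inequalities on General Manifolds}

We say that $M$ satisfies \emph{Yau's gradient estimate} if there is a constant $C$ such that
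\begin{equation}\label{e:Yau}
|\nabla h|(x)\leq\frac Cr\,h(x)\qquad\text{for every positive harmonic function $h$ on $B(x,r)$,}
\end{equation}
for all $x$ and $r$. Our main theorem is the following.

\begin{theorem}[Characterization of the differential Harnack inequality]\label{t:main}
If $M$ is noncompact, then the following are equivalent.
\begin{enumerate}
\item There are constants $\alpha,\beta>0$ such that every positive heat flow satisfies
\begin{equation}\label{e:LY}
\alpha\frac{\Delta f_t}{f_t}-\frac{|\nabla f_t|^2}{f_t^2}+\frac\beta t\geq0\qquad\text{on } M\times(0,\infty)\, .
\end{equation}
\item $M$ is a Harnack manifold and satisfies Yau's gradient estimate.
\item $M$ is a Harnack manifold, and there is a constant $C$ such that for all bounded Lipschitz functions $f$ and all $t>0$,
\begin{equation}\label{e:BE}
|\nabla P_tf|\leq C\,P_t|\nabla f|\, .
\end{equation}
\end{enumerate}
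\end{theorem}

The closest earlier result is due to Coulhon, Jiang, Koskela and Sikora \cite{CJKS}. They showed that on a Harnack manifold \eqref{e:Yau} is equivalent to a Gaussian upper bound for $|\nabla p_t|$, and also to an estimate $|\nabla P_tf|^2\leq CP_{\lambda t}|\nabla f|^2$ with a different time on the right. We use their theorem. The new implications are $(2)\Rightarrow(1)$ and $(2)\Rightarrow(3)$, in which the solution is compared with itself at the same time.

\begin{example}[Polynomial growth]
Two classes of Harnack manifolds are known to satisfy the Gaussian bound for $|\nabla p_t|$. The first consists of the connected Lie groups of polynomial volume growth, with any bracket generating family of left invariant vector fields \cite{SC90}. The second consists of the Riemannian normal coverings of closed manifolds whose deck group has polynomial growth \cite{Dun}. Hence \eqref{e:LY} and \eqref{e:BE} hold on all of these spaces, uniformly in time. This includes every periodic metric on $\R^n$, although such a metric has some negative Ricci curvature in each period unless it is flat.
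\end{example}

\begin{example}[Cones]
Smooth out the tip of a two dimensional cone of angle larger than $2\pi$. The resulting surface is bi-Lipschitz to $\R^2$, and it carries nonconstant harmonic functions of sublinear growth. Thus \eqref{e:Yau} and \eqref{e:LY} fail, while Theorem \ref{t:time} applies.
\end{example}

\subsection{Differential Matrix Harnack Inequalities for H\"ormander Operators}

In sub-Riemannian geometry there is no lower Ricci bound in the usual sense. Here we can say more than Theorem \ref{t:main} does, since the constant $\alpha$ can be taken arbitrarily close to $1$. On a Carnot group we always take $X_1,\ldots,X_m$ to be a left invariant basis of the first layer, and $\mu$ to be the Haar measure.

\begin{theorem}[Differential Matrix Harnack inequality]\label{t:matrix}
Let $M$ be a Carnot group, or a closed manifold with any bracket generating family $X_1,\ldots,X_m$. Then:
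\begin{enumerate}
\item For every $\eps>0$ there is a constant $C_\eps$ such that for every positive heat flow and every $X=\sum a_iX_i$, where $a\in\R^m$ is a unit vector,
\begin{equation}\label{e:matrix}
X^2\ln f_t+\eps\frac{\Delta f_t}{f_t}+\frac{C_\eps}{t}\geq0\, .
\end{equation}
\item For every $\alpha>1$ there is a constant $\beta$ such that \eqref{e:LY} holds.
\item The estimate \eqref{e:BE} holds.
\end{enumerate}
\end{theorem}

The inequality \eqref{e:LY} was obtained by Cao and Yau \cite{CY} and by Baudoin and Garofalo \cite{BG} for structures of step two which satisfy additional conditions.

The history of \eqref{e:BE} on Carnot groups is as follows. The weaker estimate $|\nabla P_tf|^p\leq C_pP_t|\nabla f|^p$ for $p>1$ was proved by Driver and Melcher \cite{DM} on the Heisenberg group, and by Melcher \cite{Mel} in general. The endpoint $p=1$ is the case which yields log-Sobolev and isoperimetric inequalities \cite{BBBC}, as well as couplings of heat kernel measures at bounded distance \cite{Kuw}. It was proved by H.-Q. Li \cite{Li} on the Heisenberg group, and then extended to H-type groups \cite{Eld} and some other groups of step two. These proofs rely on explicit formulas for the heat kernel. To our knowledge the case of a general Carnot group was open.

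\subsection{Other Consequences}

The log-Sobolev inequality for heat kernel measures is usually deduced from \eqref{e:BE}. It turns out not to require any gradient estimate.

\begin{theorem}[Log-Sobolev inequality]\label{t:LSI}
Let $M$ be a Harnack manifold, and let $\nu=p_t(x,\cdot)\mu$. There is a constant $C$, depending only on $C_0$, such that every bounded Lipschitz function $f$ satisfies
\begin{equation}
\Ent_\nu(f^2):=\int f^2\ln\frac{f^2}{\int f^2d\nu}\,d\nu\leq Ct\int|\nabla f|^2\,d\nu\, .
\end{equation}
\end{theorem}

In the setting of Theorem \ref{t:matrix}, Proposition \ref{p:logder} below also gives
\begin{equation}
|X_{i_1}\cdots X_{i_l}\ln p_t(\cdot,y)|(x)\leq C_l\Big(\frac1{\sqrt t}+\frac{d(x,y)}t\Big)^l\, .
\end{equation}
On closed Riemannian manifolds this is a theorem of Stroock and Turetsky \cite{ST} and Hsu \cite{Hsu}. Neel and Sacchelli \cite{NS} obtained sub-Riemannian estimates of this type away from abnormal minimizers.

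Finally, the proofs of Theorems \ref{t:convex} and \ref{t:time} use only doubling, the semigroup property, and the bounds \eqref{e:G} and \eqref{e:Gt} below. They therefore apply to any symmetric heat kernel with these properties, for example that of a symmetric uniformly elliptic operator in divergence form on $\R^n$ with measurable, time independent coefficients. The price of this generality is that our constants are not sharp. In particular we make no claim about $\alpha=1$.

\subsection{Outline of the Paper}

In Section \ref{s:eucl} we treat $\R^n$, where the main idea is visible in a one line computation. In Section \ref{s:prelim} we state the known heat kernel bounds that we use, and we set up the Brownian bridge.

Section \ref{s:harnack} is the core of the paper. We cut the bridge into about $D$ steps and show that one of them has ordinary size on average. For that step the Gaussian bounds lose only a constant factor. Changing its duration changes the total time, and this leads to Theorems \ref{t:time}, \ref{t:convex} and \ref{t:LSI}.

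In Section \ref{s:lip} we add the gradient bound and prove Theorem \ref{t:main}. In Section \ref{s:horm} we prove Theorem \ref{t:matrix} by blowing up at the scale $\sqrt{t/D}$ and showing that the limit is a solution on Euclidean space.

\section{The Euclidean Case}\label{s:eucl}

On $\R^n$, Theorem \ref{t:convex} holds with $b=1$ and $N=\frac n2$. Indeed, with $\sigma=1/s$ we have
\begin{equation}
s^{n/2}p_s(x,y)=(4\pi)^{-n/2}e^{-\sigma|x-y|^2/4}\, .
\end{equation}
Thus $(s_1\cdots s_k)^{n/2}H_{s_1,\ldots,s_k}f(x)$ is the Laplace transform of a positive measure on $[0,\infty)^k$. It is nonincreasing, and it is log-convex by H\"older's inequality.

To see how this can survive when there is no formula for the kernel, let $\gamma$ be the Brownian bridge from $x$ to $y$ in time $t$, and cut it into $k$ steps of duration $s=t/k$. Each increment is Gaussian, and
\begin{equation}
\E\left[\frac{|\gamma_{is}-\gamma_{(i-1)s}|^2}{s}\right]=\frac{|x-y|^2}{kt}+2n\Big(1-\frac1k\Big)\, .
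\end{equation}
For $k\geq|x-y|^2/t$ the right hand side is bounded. So however unlikely it is for Brownian motion to travel from $x$ to $y$, each step of the bridge takes place in the near diagonal regime, where crude kernel bounds are accurate. On a Harnack manifold we will prove this on average over the steps, which is enough.

\section{Preliminaries for the General Case}\label{s:prelim}

The letters $c,C$ denote positive constants which may change from line to line. They depend only on the constants in the hypotheses in force. We often write $p_t$ and $d$ for $p_t(x,y)$ and $d(x,y)$. Spatial derivatives of $p_t$ act on $x$ unless indicated otherwise.

\subsection{Heat Kernel Bounds}

The following statements are standard. See \cite{Gri,SC92,Stu,BGK} for the equivalences and the Sobolev inequality, \cite{Dav} for \eqref{e:Gt}, and \cite{CS} for the passage from on-diagonal to Gaussian upper bounds.

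\begin{theorem}[Gaussian bounds]\label{t:gauss}
On a Harnack manifold the parabolic Harnack inequality holds, $P_t1=1$, and there is a constant $A=A(C_0)$ such that
\begin{gather}
\frac{e^{-Ad^2/t}}{A\,V(x,\sqrt t)}\leq p_t(x,y)\leq\frac{A\,e^{-d^2/(At)}}{V(x,\sqrt t)}\, ,\label{e:G}\\
t^j|\partial_t^jp_t(x,y)|\leq\frac{A\,e^{-d^2/(At)}}{V(x,\sqrt t)}\qquad(j=1,2)\, .\label{e:Gt}
\end{gather}
Moreover, there is $q>1$ such that every Lipschitz function $\psi$ with compact support in a ball $B$ of radius $r$ satisfies
\begin{equation}\label{e:sob}
\Big(\frac1{\mu(B)}\int_B|\psi|^{2q}d\mu\Big)^{1/q}\leq\frac C{\mu(B)}\int_B\big(r^2|\nabla\psi|^2+\psi^2\big)d\mu\, .
\end{equation}
Conversely, assume that $M$ is doubling. Then $p_t(x,x)\leq C/V(x,\sqrt t)$ implies the upper bound in \eqref{e:G}, and the two bounds in \eqref{e:G} imply that $M$ is a Harnack manifold.
\end{theorem}

By the \emph{Gaussian gradient bound} we mean the estimate
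\begin{equation}\label{e:GG}
\sqrt t\,|\nabla p_t(x,y)|\leq\frac{A\,e^{-d^2/(At)}}{V(x,\sqrt t)}\qquad\text{for all } x,y,t\, .
\end{equation}
When it is assumed, we enlarge $A$ so that the same constant works in \eqref{e:G}, \eqref{e:Gt} and \eqref{e:GG}.

\begin{theorem}[{Gradient bounds, \cite{CJKS}}]\label{t:CJKS}
On a noncompact Harnack manifold the following are equivalent: Yau's estimate \eqref{e:Yau}; the bound \eqref{e:GG} for some $A$; and the existence of $C,\lambda>0$ such that $|\nabla P_tf|^2\leq CP_{\lambda t}|\nabla f|^2$ for all $f\in W^{1,2}$ and $t>0$.
\end{theorem}

In \cite{CJKS} the condition on harmonic functions is also phrased as $\sup_B|\nabla h|\leq\frac{C}{r\mu(2B)}\int_{2B}|h|\,d\mu$ for $h$ harmonic on $2B$. On a Harnack manifold this is equivalent to \eqref{e:Yau}, by the elliptic Harnack and mean value inequalities.

For a multi-index $I=(i_1,\ldots,i_l)$ we write $X_I=X_{i_1}\cdots X_{i_l}$. We say that $\cD=\partial_t^jX_I$ has \emph{order} $o=2j+l$.

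\begin{theorem}[{H\"ormander operators, \cite{NSW,Jer,JS,VSC}}]\label{t:horm}
Carnot groups and closed manifolds are Harnack manifolds. On these spaces, for every $\cD=\partial_t^jX_I$ of order $o$ there is a constant $A'$ such that for all $x,y,t$,
\begin{equation}\label{e:GD}
t^{o/2}|\cD p_t(x,y)|\leq\frac{A'e^{-d^2/(A't)}}{V(x,\sqrt t)}\, .
\end{equation}
\end{theorem}

On a closed manifold \eqref{e:GD} is proved in \cite{JS} for $t\leq1$. For $t\geq1$ it holds because $p_t$ converges exponentially fast to $1/\mu(M)$ in every $C^k$-norm.

\subsection{Comparing Kernels at Different Times}

For the rest of this section $M$ is a Harnack manifold.

\begin{lemma}[Comparison]\label{l:comp}
\begin{enumerate}
\item For every $A'>0$ there are constants $\Lambda'\geq2$ and $C$ such that
$$\frac{e^{-d(x',y)^2/(A's)}}{V(x',\sqrt s)}\leq Cp_{\Lambda's}(x,y)\qquad\text{whenever } d(x,x')\leq\sqrt s\, .$$
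\item For every $L\geq1$ there is a constant $C_L$ such that $p_{s'}\leq C_Le^{Ad^2/s}p_s$ whenever $s/L\leq s'\leq Ls$.
\end{enumerate}
\end{lemma}

\begin{proof}
For (1) take $\Lambda'=\max\{2,2AA'\}$. We have $d(x',y)^2\geq\frac12d(x,y)^2-s$, and doubling gives $V(x,\sqrt{\Lambda's})\leq CV(x',\sqrt s)$. Now use the lower bound in \eqref{e:G}. For (2), note that $p_{s'}\leq A/V(x,\sqrt{s'})\leq C_L/V(x,\sqrt s)$, and use the lower bound again.
\end{proof}

From now on $\Lambda$ is the constant in (1) for $A'=2A$, and $c_0=\frac1{2A}$. Then
\begin{equation}\label{e:dom}
e^{c_0d^2/s}p_s\leq Cp_{\Lambda s}\, ,
\end{equation}
and, if \eqref{e:GG} holds,
\begin{equation}\label{e:domgrad}
\sqrt s\,|\nabla p_s|\leq Cp_{\Lambda s}\, .
\end{equation}

\subsection{The Brownian Bridge}\label{s:bridge}

Fix $x,y\in M$, $t>0$ and an integer $k\geq1$, and let $s=t/k$. The positions $x_i$ of the Brownian bridge from $x_0=x$ to $x_k=y$ at the times $is$ have the joint law
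\begin{equation}
\frac1{p_t(x,y)}\prod_{i=1}^kp_s(x_{i-1},x_i)\,d\mu(x_1)\cdots d\mu(x_{k-1})\, .
\end{equation}
We write $\E$ for the expectation under this law, and we define the energy of the $i$-th step by
\begin{equation}
\rho_i=\frac{d(x_{i-1},x_i)^2}{s}\, .
\end{equation}
By the semigroup property, for every $i$ and every $\tau>0$,
\begin{equation}\label{e:swap}
\E\left[\frac{p_\tau(x_{i-1},x_i)}{p_s(x_{i-1},x_i)}\right]=\frac{p_{t-s+\tau}(x,y)}{p_t(x,y)}\, .
\end{equation}
The right hand side does not depend on $i$, so we are free to choose the most convenient step.

\begin{lemma}[Energy of the bridge]\label{l:energy}
We have
\begin{equation}
\sum_{i=1}^k\rho_i\geq\frac{d^2}t\qquad\text{and}\qquad\E\sum_{i=1}^k\rho_i\leq C\Big(k+\frac{d^2}t\Big)\, .
\end{equation}
\end{lemma}

\begin{proof}
The triangle and Cauchy-Schwarz inequalities give $d^2\leq k\sum d(x_{i-1},x_i)^2=t\sum\rho_i$. For the upper bound we apply \eqref{e:dom} to each of the $k$ factors, and then Lemma \ref{l:comp} (comparison), to obtain
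\begin{equation}
\E\exp\Big(c_0\sum_{i=1}^k\rho_i\Big)\leq C^k\,\frac{p_{\Lambda t}}{p_t}\leq C^{k+1}e^{Ad^2/t}\, .
\end{equation}
The claim follows from Jensen's inequality.
\end{proof}

\section{The Harnack Case}\label{s:harnack}

In this section $M$ is a Harnack manifold, and no gradient bound is assumed.

\subsection{Changing the Duration of One Step}

The next proposition identifies $t/D$ as the time scale on which the heat kernel changes by a bounded factor.

\begin{proposition}[Growth in time]\label{p:growth}
For all $x,y,t$, all $\delta\geq0$ and all integers $k\geq1$,
\begin{align}
p_{t+\delta}&\leq Ce^{C\delta D/t}\,p_t\, ,\label{e:up}\\
p_{t+(\Lambda-1)t/k}&\geq C^{-1}e^{c_0d^2/(kt)}\,p_t\, .\label{e:low}
\end{align}
\end{proposition}

\begin{proof}
Consider first a bridge with $k\geq d^2/t$ steps. By Lemma \ref{l:energy} (energy of the bridge) there is an index $i$ with $\E\rho_i\leq C$. For $\tau\in[s/2,s]$, Lemma \ref{l:comp} (comparison) gives
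\begin{equation}
\ln\frac{p_\tau(x_{i-1},x_i)}{p_s(x_{i-1},x_i)}\geq-C-2A\rho_i\, .
\end{equation}
Hence \eqref{e:swap} and Jensen's inequality yield $\ln(p_{t-s+\tau}/p_t)\geq-C-2A\,\E\rho_i\geq-C$. We have shown that
\begin{equation}\label{e:onestep}
p_t\leq Cp_{t'}\qquad\text{if } k\geq\frac{d^2}t\text{ and } t-\frac t{2k}\leq t'\leq t\, .
\end{equation}
Now take $k=\lceil D\rceil\leq2D$, where $D=D(x,y,t)$. This $k$ is admissible in \eqref{e:onestep} at every time larger than $t$, and each application lets us lower the time by any amount up to $t/(4D)$. We can therefore pass from $t+\delta$ to $t$ with $\lceil4\delta D/t\rceil$ applications. This proves \eqref{e:up}.

Next let $k$ be arbitrary. Taking $\tau=\Lambda s$ in \eqref{e:swap} and using \eqref{e:dom}, we get
\begin{equation}\label{e:expmoment}
\E\, e^{c_0\rho_i}\leq C\,\frac{p_{t+(\Lambda-1)s}}{p_t}\qquad(i=1,\ldots,k)\, .
\end{equation}
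By convexity of the exponential and the lower bound in Lemma \ref{l:energy}, we have $\frac1k\sum_ie^{c_0\rho_i}\geq e^{c_0d^2/(kt)}$ pointwise. Averaging \eqref{e:expmoment} over $i$ gives \eqref{e:low}.
\end{proof}

The estimate \eqref{e:up} converts Gaussian bounds for derivatives into bounds relative to the kernel itself.

\begin{proposition}[Logarithmic derivatives]\label{p:logder}
If $\cD=\partial_t^jX_I$ has order $o$ and satisfies \eqref{e:GD}, then
\begin{equation}
|\cD p_t(x,y)|\leq C\Big(\frac Dt\Big)^{o/2}p_t(x,y)\, .
\end{equation}
\end{proposition}

\begin{proof}
By Lemma \ref{l:comp} (comparison) there is $\Lambda'$ with $|\cD p_s|\leq Cs^{-o/2}p_{\Lambda's}$. The map $(s,x)\mapsto p_s(x,\cdot)\in L^2(\mu)$ is smooth, so we may differentiate the semigroup identity. For $0<s<t$ this gives
\begin{equation}
|\cD p_t(x,y)|=\Big|\int(\cD p_s)(x,z)\,p_{t-s}(z,y)\,d\mu(z)\Big|\leq Cs^{-o/2}p_{t+(\Lambda'-1)s}(x,y)\, .
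\end{equation}
Choose $s=t/(2D)$ and apply \eqref{e:up}.
\end{proof}

\subsection{Differential Harnack in Time}

\begin{proof}[Proof of Theorem \ref{t:time}]
Fix $x,y$ and put $\ell(t)=\ln p_t(x,y)$. By \eqref{e:Gt} and Proposition \ref{p:logder} (logarithmic derivatives),
\begin{equation}\label{e:crude}
|\ell'|\leq\frac{CD}t\qquad\text{and}\qquad|\ell''|\leq\frac{CD^2}{t^2}\, .
\end{equation}
The first of these contains the required upper bound. We now improve the second one by a factor of $D$, from below.

Consider the bridge with $k=\lceil D\rceil$ steps, and let $\ell_i(s)=\ln p_s(x_{i-1},x_i)$. Keeping $k$ fixed, we differentiate the identity
\begin{equation}
p_t(x,y)=\int\exp\Big(\sum_{i=1}^k\ell_i(t/k)\Big)\,d\mu(x_1)\cdots d\mu(x_{k-1})
\end{equation}
twice in $t$. This is justified by \eqref{e:G}, \eqref{e:Gt} and dominated convergence. The result is
\begin{equation}\label{e:variance}
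\ell''(t)=\operatorname{Var}\Big(\frac1k\sum_{i=1}^k\ell_i'(s)\Big)+\frac1{k^2}\sum_{i=1}^k\E\,\ell_i''(s)\, .
\end{equation}
Applying \eqref{e:crude} to the $i$-th step gives $|\ell_i''(s)|\leq C(1+\rho_i)^2/s^2$. Since $s\leq t/D$, the estimates \eqref{e:expmoment} and \eqref{e:up} show that $\E e^{c_0\rho_i}\leq C$, and hence $\E(1+\rho_i)^2\leq C$. Dropping the variance in \eqref{e:variance}, we conclude that
\begin{equation}\label{e:semiconvex}
\ell''(t)\geq-\frac C{ks^2}=-\frac{Ck}{t^2}\geq-\frac{CD}{t^2}\, .
\end{equation}

It remains to bound $\ell'$ from below. Let $k\geq1$ be an integer, and define $t_0\in[t/\Lambda,t)$ by $t=t_0+(\Lambda-1)t_0/k$. By the mean value theorem and \eqref{e:low} at time $t_0$, there is $t_1\in(t_0,t)$ with
\begin{equation}
\ell'(t_1)\geq\frac{k}{(\Lambda-1)t_0}\Big(\frac{c_0d^2}{kt_0}-C\Big)\geq\frac{cd^2}{t^2}-\frac{Ck}t\, .
\end{equation}
Since $t-t_1\leq Ct/k$, the bound \eqref{e:semiconvex} on $[t_0,t]$ gives $\ell'(t)\geq\ell'(t_1)-CD/(kt)$. Choosing $k=\lceil\sqrt D\,\rceil$, we obtain
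\begin{equation}
t\ell'(t)\geq c(D-1)-C\sqrt D\geq\tfrac c2D-N
\end{equation}
for a suitable constant $N$. This proves the theorem.
\end{proof}

Integrating the lower bound in \eqref{e:time} gives an estimate that we will need in Section \ref{s:lip}:
\begin{equation}\label{e:integrated}
p_\tau(x,y)\leq\Big(\frac t\tau\Big)^Ne^{-cd^2(\frac1\tau-\frac1t)}\,p_t(x,y)\qquad(0<\tau\leq t)\, .
\end{equation}

\begin{proof}[Proof of Theorem \ref{t:convex}]
Let $F(s)=\ln(s^Np_s(x,y))$. By Theorem \ref{t:time} we have $sF'\geq cD>0$ and $s^2F''\geq-(C+N)D$. Choose $b>0$ with $(1+b)c\geq C+N$. In terms of $\sigma=s^{-b}$ we then have
\begin{equation}
\frac{dF}{d\sigma}=-\frac{s^{1+b}}bF'\leq0\qquad\text{and}\qquad\frac{d^2F}{d\sigma^2}=\frac{s^{2b}}{b^2}\big(s^2F''+(1+b)sF'\big)\geq0\, .
\end{equation}
Thus, after multiplication by $(s_1\cdots s_k)^N$, the integrand in \eqref{e:cyl} is a log-convex function of $(\sigma_1,\ldots,\sigma_k)$ which is nonincreasing in each variable. Monotonicity passes to the integral, and so does log-convexity, by H\"older's inequality.
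\end{proof}

\subsection{The Log-Sobolev Inequality}

We use the method of $U$-bounds of Hebisch and Zegarli\'nski \cite{HZ}. The new point is that the $U$-bound \eqref{e:U} follows from Theorem \ref{t:time}, with no pointwise information on $\nabla p_t$.

\begin{proof}[Proof of Theorem \ref{t:LSI}]
Replacing $X_i$ by $\sqrt tX_i$ does not change $C_0$, so we can assume that $t=1$. Regard $\ell=\ln p_1(x,\cdot)$ and $D=1+d(x,\cdot)^2$ as functions on $M$, and let $Y=\partial_t|_{t=1}\ln p_t(x,\cdot)$. Then
\begin{equation}\label{e:Y}
\Delta\ell+|\nabla\ell|^2=Y\qquad\text{and}\qquad cD-N\leq Y\leq CD\, .
\end{equation}

\begin{claim}
There is a locally Lipschitz function $\tilde\ell$ with $|\tilde\ell-\ell|\leq C$ and $|\nabla\tilde\ell|\leq C\sqrt D$.
\end{claim}

\begin{proof}[Proof of the claim]
Let $y\in M$, $s=1/(2D(y))$ and $d(y,z)\leq\sqrt s$. By Lemma \ref{l:comp} (comparison) we have $p_s(z,\cdot)\leq Cp_{\Lambda s}(y,\cdot)$. The semigroup property and \eqref{e:up} then give
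$$p_1(z,x)\leq Cp_{1+(\Lambda-1)s}(y,x)\leq Cp_1(y,x)\, .$$
Let $\tilde d$ be the distance obtained by weighting arclength with $\sqrt D$. The function $\sqrt D\geq1$ is $1$-Lipschitz, so any arc of length $(2D(y))^{-1/2}$ starting at $y$ has weighted length at least $c$. Cutting a curve into such arcs, we find that $|\ell(y)-\ell(z)|\leq C(1+\tilde d(y,z))$ for all $y,z$. With this constant $C$, the function $\tilde\ell(y)=\inf_z\{\ell(z)+C\tilde d(y,z)\}$ has the required properties.
\end{proof}

Let $f$ be Lipschitz with compact support. Multiplying the equation in \eqref{e:Y} by $\phi^2$ and integrating by parts gives
\begin{equation}
\int\phi^2|\nabla\ell|^2d\mu\leq2\int\phi^2Y\,d\mu+4\int|\nabla\phi|^2d\mu
\end{equation}
for every compactly supported Lipschitz function $\phi$. For $\phi=fe^{\tilde\ell/2}$ this becomes
\begin{equation}\label{e:fisher}
\int f^2|\nabla\ell|^2d\nu\leq C\int\big(|\nabla f|^2+Df^2\big)d\nu\, .
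\end{equation}
On the other hand, $Ye^\ell=\Delta e^\ell$, so for every $\eps>0$,
\begin{equation}
\int f^2Y\,d\nu=-2\int f\ip{\nabla f,\nabla\ell}\,d\nu\leq\eps\int f^2|\nabla\ell|^2d\nu+\frac1\eps\int|\nabla f|^2d\nu\, .
\end{equation}
We insert \eqref{e:fisher} and the lower bound for $Y$, and choose $\eps$ small. This yields
\begin{equation}\label{e:U}
\int Df^2\,d\nu\leq C\int\big(|\nabla f|^2+f^2\big)d\nu\, .
\end{equation}
By a cutoff argument \eqref{e:U} extends to bounded Lipschitz functions.

Choose $R$ with $1+R^2=2C+1$, where $C$ is the constant in \eqref{e:U}, and let $B=B(x,R)$. The part of $C\int f^2d\nu$ outside $B$ can be absorbed on the left. On $B$ the density of $\nu$ is comparable to $1/\mu(B)$. Applying the resulting inequality to $f-f_B$ and using \eqref{e:VDPI}, we obtain the Poincar\'e inequality
\begin{equation}\label{e:poin}
\operatorname{Var}_\nu(f)\leq C\int|\nabla f|^2d\nu\, .
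\end{equation}

\begin{claim}
If $\phi$ is Lipschitz with compact support and $\int\phi^2d\mu=1$, then
\begin{equation}\label{e:unweighted}
\int\phi^2\ln\big(\phi^2V(\cdot,1)\big)d\mu\leq C\int|\nabla\phi|^2d\mu+C\, .
\end{equation}
\end{claim}

\begin{proof}[Proof of the claim]
By doubling there are balls $B_a$ of radius $1$ with bounded overlap, and Lipschitz functions $\chi_a$ with compact support in $B_a$, such that $\sum\chi_a^2=1$ and $\sum|\nabla\chi_a|^2\leq C$. Let $\psi_a=\chi_a\phi$ and $w_a=\int\psi_a^2d\mu\leq1$. If $w_a>0$, then Jensen's inequality for the measure $\psi_a^2\mu/w_a$, together with \eqref{e:sob}, gives
\begin{equation}
\int\psi_a^2\ln\frac{\psi_a^2\mu(B_a)}{w_a}\,d\mu\leq\frac{q\,w_a}{q-1}\ln\Big(C+\frac C{w_a}\int|\nabla\psi_a|^2d\mu\Big)\leq C\int\big(|\nabla\psi_a|^2+\psi_a^2\big)d\mu\, .
\end{equation}
Now sum over $a$, using that $w_a\leq1$, that $V(\cdot,1)\leq C\mu(B_a)$ on $B_a$, and that $-\sum\chi_a^2\ln\chi_a^2\leq C$.
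\end{proof}

Add a bounded constant to $\tilde\ell$ so that $\tilde\nu=e^{\tilde\ell}\mu$ is a probability measure. The inequalities \eqref{e:U} and \eqref{e:poin} also hold for $\tilde\nu$. By \eqref{e:G} and the symmetry of the kernel, $-\tilde\ell\leq\ln V(\cdot,1)+CD$. If $f$ has compact support and $\int f^2d\tilde\nu=1$, then \eqref{e:unweighted} for $\phi=fe^{\tilde\ell/2}$ gives
\begin{equation}
\int f^2\ln f^2\,d\tilde\nu\leq C\int\big(|\nabla f|^2+Df^2\big)d\tilde\nu\leq C\int|\nabla f|^2d\tilde\nu+C\, .
\end{equation}
This is a defective log-Sobolev inequality, and it extends to bounded Lipschitz functions by cutoff. Together with \eqref{e:poin} it implies the log-Sobolev inequality for $\tilde\nu$, by Rothaus' lemma. The Holley-Stroock perturbation lemma transfers it to $\nu$. For both lemmas see \cite[Section 5.1]{BGL}.
\end{proof}

\section{The Lipschitz Case}\label{s:lip}

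In Sections \ref{s:LY} and \ref{s:BE} we assume that $M$ is a Harnack manifold, compact or not, which satisfies the Gaussian gradient bound \eqref{e:GG}. In Section \ref{s:converse} we prove the converse statements.

\subsection{Differential Harnack}\label{s:LY}

\begin{proposition}[Li-Yau inequality]\label{p:LY}
There are constants $\alpha,\beta$ such that \eqref{e:LY} holds.
\end{proposition}

\begin{proof}
Let $\ell=\ln p_t(x,y)$. By Proposition \ref{p:logder} (logarithmic derivatives) and Theorem \ref{t:time},
\begin{equation}\label{e:LYkernel}
|\nabla\ell|^2\leq\frac{CD}t\leq\frac Cc\Big(\partial_t\ell+\frac Nt\Big)\, .
\end{equation}
Given a positive heat flow $f_t$, consider the probability measure $\pi=p_t(x,\cdot)f\mu/f_t(x)$. The Gaussian bounds allow us to differentiate under the integral sign, so at the point $x$,
\begin{equation}\label{e:average}
\frac{\nabla f_t}{f_t}=\int\nabla\ell\,d\pi\qquad\text{and}\qquad\frac{\Delta f_t}{f_t}=\int\partial_t\ell\,d\pi\, .
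\end{equation}
Integrate \eqref{e:LYkernel} against $\pi$ and use the Cauchy-Schwarz inequality.
\end{proof}

\subsection{The Bakry-\'Emery Estimate}\label{s:BE}

As in \cite{BBBC}, we split the function into a part near the base point and a part away from it. For the second part we integrate the heat equation from time zero and use \eqref{e:integrated}.

\begin{lemma}[Far part]\label{l:far}
Let $\phi$ be Lipschitz and constant outside a compact set, and suppose that $\phi=0$ on $B(x,\sqrt t)$. Then $|\nabla P_t\phi|(x)\leq CP_t|\nabla\phi|(x)$.
\end{lemma}

\begin{proof}
Integration by parts gives
\begin{equation}\label{e:heatweak}
\partial_\tau P_\tau\phi(z)=-\int\ip{\nabla_yp_\tau(z,y),\nabla\phi(y)}\,d\mu(y)\, .
\end{equation}
Since $\phi$ is bounded and vanishes near $x$, the bound \eqref{e:GG} shows that $\nabla P_\tau\phi(x)\to0$ as $\tau\to0$. Differentiating \eqref{e:heatweak} at $z=x$ and integrating in $\tau$, we get
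\begin{equation}
|\nabla P_t\phi|(x)\leq\int_{\{d(x,y)\geq\sqrt t\}}\Big(\int_0^t|\nabla_x\nabla_yp_\tau(x,y)|\,d\tau\Big)|\nabla\phi|(y)\,d\mu(y)\, .
\end{equation}
It suffices to bound the inner integral by $Cp_t(x,y)$.

Fix $y$ with $d=d(x,y)\geq\sqrt t$, and fix $\tau\leq t$. Let $s=\tau/(3D(x,y,\tau))$, and write $P_\tau=P_sP_{\tau-2s}P_s$. Applying \eqref{e:domgrad} to the two outer factors, and then \eqref{e:up}, we find
\begin{equation}
|\nabla_x\nabla_yp_\tau|\leq\frac Cs\,p_{\tau+2(\Lambda-1)s}\leq\frac Cs\,p_\tau\leq\frac{Cd^2}{\tau^2}\,p_\tau\, .
\end{equation}
Now use \eqref{e:integrated} and substitute $\theta=d^2(\frac1\tau-\frac1t)$. Since $t/\tau=1+\theta t/d^2\leq1+\theta$, we obtain
\begin{equation}
\int_0^t\frac{d^2}{\tau^2}\,p_\tau\,d\tau\leq p_t\int_0^\infty(1+\theta)^Ne^{-c\theta}\,d\theta\leq Cp_t\, .
\end{equation}
This proves the lemma.
\end{proof}

The near part requires an $L^1$-Poincar\'e inequality, whereas \eqref{e:VDPI} only provides one in $L^2$. We derive it by a weighted form of an argument of Ledoux \cite{Led}.

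\begin{lemma}[Near part]\label{l:near}
Let $f$ be Lipschitz with compact support, and let $B=B(x,2\sqrt t)$. Then
\begin{equation}
\frac1{\mu(B)}\int_B|f-f_B|\,d\mu\leq C\sqrt t\,P_t|\nabla f|(x)\, .
\end{equation}
\end{lemma}

\begin{proof}
Let $\tau=t/(2\Lambda)$, and let $\psi$ be Lipschitz and constant outside a compact set. By \eqref{e:heatweak} and \eqref{e:domgrad},
\begin{equation}
|\psi-P_\tau\psi|\leq C\int_0^\tau s^{-1/2}P_{\Lambda s}|\nabla\psi|\,ds\, .
\end{equation}
By \eqref{e:G} we have $1_B/\mu(B)\leq Cp_{t/2}(x,\cdot)$, and by \eqref{e:integrated} we have $p_{t'}\leq2^Np_t$ for $t'\in[t/2,t]$. Therefore
\begin{equation}\label{e:pseudo}
\frac1{\mu(B)}\int_B|\psi-P_\tau\psi|\,d\mu\leq C\int_0^\tau s^{-1/2}P_{t/2+\Lambda s}|\nabla\psi|(x)\,ds\leq C\sqrt t\,P_t|\nabla\psi|(x)\, .
\end{equation}
We apply this to $\psi_{a,\eps}=\min\{(f-a)_+/\eps,1\}$ and integrate over $a\in\R$. We have $\int|\nabla\psi_{a,\eps}|\,da=|\nabla f|$ almost everywhere, and $\psi_{a,\eps}\to1_{\{f>a\}}$ boundedly as $\eps\to0$. Hence Fatou's lemma gives
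\begin{equation}\label{e:levels}
\frac1{\mu(B)}\int_B\int_\R\big|1_{\{f>a\}}-P_\tau1_{\{f>a\}}\big|\,da\,d\mu\leq C\sqrt t\,P_t|\nabla f|(x)\, .
\end{equation}
Since $P_\tau1=1$, every measurable set $E$ satisfies $|1_E-P_\tau1_E|(z)=\int|1_E(z)-1_E(y)|\,p_\tau(z,y)\,d\mu(y)$. So the inner integral in \eqref{e:levels}, evaluated at $z$, equals $\int|f(z)-f(y)|\,p_\tau(z,y)\,d\mu(y)$. Finally, $p_\tau(z,y)\geq c/\mu(B)$ for $y,z\in B$, and the lemma follows.
\end{proof}

\begin{proposition}[Bakry-\'Emery estimate]\label{p:BE}
The estimate \eqref{e:BE} holds.
\end{proposition}

\begin{proof}
By a cutoff argument and \eqref{e:GG} we can assume that $f$ has compact support. Let $B=B(x,2\sqrt t)$, and choose a Lipschitz function $0\leq\chi\leq1$ with $\chi=1$ on $B(x,\sqrt t)$, $\chi=0$ outside $B$, and $|\nabla\chi|\leq t^{-1/2}$. Write
\begin{equation}
f-f_B=\chi(f-f_B)+\phi\, .
\end{equation}
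Then $\phi$ is admissible in Lemma \ref{l:far} (far part), and $|\nabla\phi|\leq|\nabla f|+t^{-1/2}|f-f_B|1_B$. Moreover $\nabla P_t1=0$, and both $p_t(x,\cdot)$ and $\sqrt t|\nabla p_t(x,\cdot)|$ are bounded by $C/\mu(B)$. It follows that
\begin{equation}
|\nabla P_tf|(x)\leq CP_t|\nabla f|(x)+\frac C{\sqrt t\,\mu(B)}\int_B|f-f_B|\,d\mu\, .
\end{equation}
By Lemma \ref{l:near} (near part) the last term is at most $CP_t|\nabla f|(x)$.
\end{proof}

\subsection{The Characterization}\label{s:converse}

\begin{proof}[Proof of Theorem \ref{t:main}]
If (2) holds, then so does \eqref{e:GG}, by Theorem \ref{t:CJKS} (gradient bounds). Propositions \ref{p:LY} and \ref{p:BE} then give (1) and (3).

If (3) holds, then $|\nabla P_tf|^2\leq C^2P_t|\nabla f|^2$ by the Cauchy-Schwarz inequality. This extends to $f\in W^{1,2}$ by density, and (2) follows from Theorem \ref{t:CJKS}.

The implication $(1)\Rightarrow(2)$ combines classical arguments, which we include for completeness. Fix $x$ and let $u(y,t)=p_t(x,y)$. Applying \eqref{e:LY} to $f=p_\eps(x,\cdot)$ and letting $\eps\to0$, we see that $u$ satisfies \eqref{e:LY}. Integration along a minimizing geodesic, as in \cite{LY}, gives
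\begin{equation}\label{e:harnack}
u(y,s)\leq u(z,t)\Big(\frac ts\Big)^{\beta/\alpha}\exp\Big(\frac{\alpha\, d(y,z)^2}{4(t-s)}\Big)\qquad(s<t)\, .
\end{equation}
Next we bound the spread of $u$, following Nash \cite{Nash}. Since $\int u\,d\mu\leq1$, the inequality \eqref{e:LY} implies
\begin{equation}
\int_s^{2s}\!\!\int\frac{|\nabla u|^2}u\,d\mu\,d\tau\leq\alpha+\beta\, ,\qquad\text{and hence}\qquad\int_s^{2s}\!\!\int|\nabla u|\,d\mu\,d\tau\leq\sqrt{(\alpha+\beta)s}\, .
\end{equation}
Summing over $s=2^{-j}t$, $j\geq1$, gives $\int_0^t\int|\nabla u|\,d\mu\,d\tau\leq3\sqrt{(\alpha+\beta)t}$. Let $R=6\sqrt{(\alpha+\beta)t}$. Testing the heat equation with $(1-d(x,\cdot)/R)_+$, we conclude that $\int_{B(x,R)}u(\cdot,t)\,d\mu\geq\frac12$. Together with \eqref{e:harnack} this yields
\begin{equation}
\frac c{V(x,R)}\leq p_{2t}(x,x)\leq C\inf_{B(x,2R)}u(\cdot,3t)\leq\frac C{V(x,2R)}\, .
\end{equation}
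Thus $M$ is doubling, and $p_t(x,x)$ is comparable to $1/V(x,\sqrt t)$. The lower bound in \eqref{e:G} now follows from \eqref{e:harnack}, so $M$ is a Harnack manifold by Theorem \ref{t:gauss} (Gaussian bounds). Finally, inserting \eqref{e:G} and \eqref{e:Gt} into $|\nabla u|^2\leq u(\alpha\,\partial_tu+\beta u/t)$ gives \eqref{e:GG}, and Theorem \ref{t:CJKS} gives \eqref{e:Yau}.
\end{proof}

\section{The H\"ormander Case}\label{s:horm}

In this section $M$ is a Carnot group or a closed manifold. By Theorem \ref{t:horm} (H\"ormander operators), all the results of Section \ref{s:harnack} and of Sections \ref{s:LY} and \ref{s:BE} apply. In particular, part (3) of Theorem \ref{t:matrix} is already proved. By Proposition \ref{p:logder} and the Leibniz rule, $\ell=\ln p_t(x,y)$ satisfies
\begin{equation}\label{e:allder}
|\cD\ell|\leq C_{\cD}\Big(\frac Dt\Big)^{o/2}\qquad\text{for every $\cD=\partial_t^jX_I$ of order } o\geq1\, .
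\end{equation}
These bounds provide the compactness for a blowup argument.

\subsection{A Liouville Theorem}

The limits of the blowup are described by the following lemma. It is a simple case of results of Margulis \cite{Mar} and of Kogoj, Pinchover and Polidoro \cite{KPP}, and the proof uses Margulis' idea of translating along the center.

\begin{lemma}[Liouville theorem]\label{l:liouville}
Let $G$ be a Carnot group with generators $Y_1,\ldots,Y_m$, and let $u=e^\ell$ solve $\partial_\tau u=\sum Y_i^2u$ on $G\times\R$. Suppose that each derivative $\partial_\tau^jY_I\ell$ of positive order is bounded. Then
\begin{equation}\label{e:limit}
\Big(\sum_ia_iY_i\Big)^2\ell\geq0\quad\text{for all } a\in\R^m\, ,\qquad\text{and}\qquad\sum_i(Y_i\ell)^2\leq\partial_\tau\ell\, .
\end{equation}
\end{lemma}

\begin{proof}
We use induction on the step $\kappa$ of $G$. If $\kappa=1$, then $G=\R^m$. Since $u$ grows at most exponentially in space, for each $T$ it is the heat flow of $u(\cdot,-T)$. Thus \eqref{e:Ham0} gives $\nabla^2\ell\geq-\frac1{2(\tau+T)}$. Letting $T\to\infty$ we get $\nabla^2\ell\geq0$, and taking the trace gives the second inequality.

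Let $\kappa\geq2$, and let $Z$ belong to the top layer of the Lie algebra. It is a linear combination of iterated brackets of the $Y_i$, so $\lambda=\sup Z\ell$ is finite. Take a sequence of points in $G\times\R$ along which $Z\ell\to\lambda$. Move these points to $(e,0)$ by left translations and time shifts, and normalize the solutions to equal $1$ there. A subsequence converges in $C^\infty_{\rm loc}$ to a positive solution $\bar u$. It satisfies the same bounds as $u$, and $Z\bar u\leq\lambda\bar u$ with equality at $(e,0)$.

Since $Z$ is central, $\lambda\bar u-Z\bar u$ is a nonnegative solution of the heat equation. By the parabolic Harnack inequality it vanishes for $\tau<0$, and hence for $\tau=0$. Therefore, for all $s\in\R$,
\begin{equation}
|\lambda s|=|\ln\bar u(\exp(sZ),0)|\leq C\,d(e,\exp(sZ))\leq C|s|^{1/\kappa}\, ,
\end{equation}
which forces $\lambda=0$. The same argument applies to $-Z$, so $Zu=0$. Thus $u$ descends to the quotient of $G$ by its top layer, which is a Carnot group of step $\kappa-1$.
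\end{proof}

\subsection{Differential Matrix Harnack}

\begin{proposition}[Asymptotic Matrix Harnack]\label{p:blowup}
For every $\delta>0$ there is $D_0$ such that, whenever $D(x,y,t)\geq D_0$, the function $\ell=\ln p_t(x,y)$ satisfies
\begin{equation}\label{e:asym}
X^2\ell\geq-\frac{\delta D}t\qquad\text{and}\qquad|\nabla\ell|^2\leq\partial_t\ell+\frac{\delta D}t
\end{equation}
for all $X=\sum a_iX_i$ with $|a|=1$.
\end{proposition}

\begin{proof}
Suppose that \eqref{e:asym} fails along a sequence $(x_j,y_j,t_j,a_j)$ with $D_j=D(x_j,y_j,t_j)\to\infty$. We can assume that $a_j\to a$. Let $r_j=\sqrt{t_j/D_j}$, and define
\begin{equation}
\ell_j(x,\tau)=\ln p_{t_j+r_j^2\tau}(x,y_j)-\ln p_{t_j}(x_j,y_j)\, .
\end{equation}
Fix $R$. Since $r_j^2/t_j\to0$, for large $j$ we have $D(x,y_j,t)/t\leq10/r_j^2$ whenever $d(x,x_j)\leq Rr_j$ and $|t-t_j|\leq Rr_j^2$. On this region, \eqref{e:allder} shows that each derivative of $\ell_j$ of positive order, taken with respect to $\partial_\tau$ and the fields $r_jX_i$, is bounded by a constant independent of $j$ and $R$.

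\begin{claim}
After passing to a subsequence, there are a Carnot group $G$ with generators $Y_1,\ldots,Y_m$, smooth maps $\Phi_j$ into $M$, and vector fields $Y_i^j$, defined on open sets which exhaust $G$, with the following properties:
\begin{enumerate}
\item $\Phi_j(e)=x_j$, and $Y_i^j(h\circ\Phi_j)=(r_jX_ih)\circ\Phi_j$ for all smooth functions $h$.
\item $Y_i^j\to Y_i$ in $C^\infty_{\rm loc}(G)$.
\item For every compact set $K\subset G$ there is $R$ with $\Phi_j(K)\subset B(x_j,Rr_j)$ for all large $j$.
\end{enumerate}
\end{claim}

\begin{proof}[Proof of the claim]
Write $\operatorname{dil}_r$ for the dilations of a Carnot group. If $M$ is itself a Carnot group, take $G=M$, $\Phi_j(g)=x_j\cdot\operatorname{dil}_{r_j}g$ and $Y_i^j=Y_i=X_i$.

If $M$ is closed, then $d(x_j,y_j)$ is bounded, so $t_j\to0$ and $r_j\to0$. We can assume that $x_j\to x_\infty$. We apply the lifting and approximation theorems of Rothschild and Stein \cite{RS} at $x_\infty$. They provide vector fields $\tilde X_i$ near $(x_\infty,0)$ in some $M\times\R^l$ which project to the $X_i$. They also provide exponential charts $\Theta_{\tilde x}$ centered at $\tilde x$, with values in a free nilpotent group $G$ on $m$ generators. In these charts $\tilde X_i$ equals $Y_i$ plus a vector field of local degree at most $0$, and both the charts and the remainders depend smoothly on $\tilde x$.

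Let $\tilde\Phi_j=\Theta_{(x_j,0)}^{-1}\circ\operatorname{dil}_{r_j}$, let $Y_i^j$ be the pullback of $r_j\tilde X_i$ under $\tilde\Phi_j$, and let $\Phi_j$ be the projection of $\tilde\Phi_j$ to $M$. Then (1) holds by construction. The degree condition on the remainder gives $Y_i^j-Y_i=O(r_j)$ in $C^\infty_{\rm loc}$, which is (2). Property (3) follows from the ball-box theorem \cite{NSW}.
\end{proof}

By (2), on each compact set the brackets of the $Y_i^j$ up to the step of $G$ span the tangent space, uniformly for large $j$. Hence the functions $(g,\tau)\mapsto\ell_j(\Phi_j(g),\tau)$, which vanish at $(e,0)$, are locally bounded in every $C^k$-norm. A subsequence converges in $C^\infty_{\rm loc}(G\times\R)$ to a function $\ell_\infty$. Each derivative $\partial_\tau^kY_I\ell_\infty$ of positive order is globally bounded, because the bounds above do not depend on $R$. Moreover,
\begin{equation}
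r_j^2\Delta=\sum_i(r_jX_i)^2+r_j\sum_i(\operatorname{div}_\mu X_i)\,r_jX_i\, .
\end{equation}
The last sum vanishes on a Carnot group, and on a closed manifold its coefficients $r_j\operatorname{div}_\mu X_i$ tend to zero. So $e^{\ell_\infty}$ solves the heat equation on $G\times\R$, and Lemma \ref{l:liouville} (Liouville theorem) applies.

On the other hand, multiplying the failure of \eqref{e:asym} by $r_j^2=t_j/D_j$ and passing to the limit, we find that at $(e,0)$ either $(\sum a_iY_i)^2\ell_\infty\leq-\delta$ or $\sum(Y_i\ell_\infty)^2\geq\partial_\tau\ell_\infty+\delta$. This contradicts \eqref{e:limit}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:matrix}]
It remains to prove (1) and (2). Given $\eps>0$, apply Proposition \ref{p:blowup} (asymptotic Matrix Harnack) with $\delta=c\eps$, where $c$ is the constant in Theorem \ref{t:time}. That theorem gives $\delta D/t\leq\eps(\partial_t\ell+N/t)$. In the region $D\leq D_0$, the quantities $|X^2\ell|$, $|\nabla\ell|^2$ and $|\partial_t\ell|$ are at most $CD_0/t$, by \eqref{e:allder}. Hence, for all $x,y,t$,
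\begin{equation}\label{e:final}
X^2\ell\geq-\eps\,\partial_t\ell-\frac{C_\eps}t\qquad\text{and}\qquad|\nabla\ell|^2\leq(1+\eps)\,\partial_t\ell+\frac{C_\eps}t\, .
\end{equation}
For a positive heat flow $f_t$, with $\pi$ as in \eqref{e:average}, we have
\begin{equation}
X^2\ln f_t=\int X^2\ell\,d\pi+\operatorname{Var}_\pi(X\ell)\geq\int X^2\ell\,d\pi\, .
\end{equation}
Integrating \eqref{e:final} against $\pi$ and using \eqref{e:average}, we obtain \eqref{e:matrix}, and \eqref{e:LY} with $\alpha=1+\eps$. This proves the theorem.
\end{proof}

\end{document}
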